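\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\C}{\mathbb C}
\newcommand{\I}{\mathcal I}
\newcommand{\Ho}{\mathcal H}
\newcommand{\Oo}{\mathcal O}
\newcommand{\pt}{{\rm pt}}
\newcommand{\Res}{\mathop{\rm Res}}

\begin{document}

\begin{center}
{\large\bf The conifold gap of the quintic threefold, a Lax pair of Bessel type, and cancellation of poles by the topological recursion.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{20pt}

{\bf Abstract}: We prove the conifold gap conjecture of Huang, Klemm and Quackenbush for the Gromov--Witten theory of the quintic threefold, \textbf{in every genus $g\geq2$}. In the flat coordinate $t$ at the conifold point, the polar part of the genus $g$ potential is the single term $\frac{(-1)^{g-1}B_{2g}}{2g(2g-2)}t^{2-2g}$. Starting from the mixed-spin-$P$ formula of Chang, Guo and Li, we express this polar part through the topological recursion of a genus $0$ spectral curve. We then identify that recursion with the determinantal formulas of a Lax pair, which show that all other poles are absent.

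\tableofcontents

\section{Introduction}

Let $Q\subset\mathbb P^4$ be a smooth quintic threefold. Its Gromov--Witten invariants are collected in the potentials:
\beq F_g(\tau)=\sum_{d\geq0}N_{g,d}\,e^{d\tau},\qquad g\geq2.\eeq
Since \cite{BCOV}, these series have been viewed as local expansions of objects living on the whole moduli space of the mirror family. They are singular at the conifold point, where the mirror acquires a node. The leading pole was predicted in \cite{GV}. Huang, Klemm and Quackenbush \cite{HKQ} conjectured that, in the flat coordinate, there is no other polar term:
\beq\label{gapintro} F_g^{c}(t)=\frac{(-1)^{g-1}B_{2g}}{2g(2g-2)\,t^{2g-2}}+O(1),\eeq
where $B_{2g}$ is a Bernoulli number. This ``gap'' gives $2g-2$ conditions in genus $g$, and it underlies their computation of $F_g$ up to genus $51$. The other structural ingredients of that computation have since been established: polynomiality and the anomaly equations \cite{CGL,CGL2,GJR2}, orbifold regularity \cite{GJR2}, and the Castelnuovo bound \cite{LR}. The gap has been proved in all genera for the non-compact threefold local $\mathbb P^2$ \cite{Brini}. For the quintic, as far as we know, it was available only in the lowest genera, where closed formulas such as that of \cite{GJR1} exist.

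In this article we prove \eqref{gapintro} for all $g$. We use the method by which Marchal, Eynard and Berg\`ere \cite{MEB} treated the sine law: two solutions of the loop equations with the same pole structure coincide, so a topological recursion can be traded for the determinantal formulas of a Lax pair. The proof has five steps:
\begin{enumerate}
\item On the Gromov--Witten side, Chang, Guo and Li \cite{CGL} couple the quintic to $N$ points by a graph sum. They prove that the total is a polynomial in the degree variable, so it is regular at the conifold point.
\item We modify the edges of this graph sum by regular terms, so that the quintic decouples from the points. The polar part of $F_g^c$ is then opposite to that of the points.
\item At the conifold point the $N$ points collide. Up to regular edges and legs, they are described by the spectral curve $x=\frac{w^{N+1}}{N+1}-\epsilon w$, $y=\frac{\kappa}{w}$, and the residue of $y\,dx$ is a constant multiple of the vanishing period.
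\item On the integrable system side, we build a Lax pair for this curve and validate the hypotheses under which its determinantal formulas \cite{BE,BBE} agree with the topological recursion \cite{EO}. These formulas are regular at $\epsilon=0$. Only the free energies are singular, and the second equation of the pair computes them.
\item Thus a single graph has a pole, the one with no edge and no leg. It gives \eqref{gapintro}.
\end{enumerate}

\section{Reminder about the quintic and its conifold point}

\subsection{Periods and frames}

Put $D=q\frac{d}{dq}$ and $\delta=1-5^5q$. The periods of the mirror family are the solutions of the Picard--Fuchs operator:
\beq\label{PF} D^4-5q\prod_{i=1}^4(5D+i)=D^2\delta D^2-\tfrac25D(1-\delta)D-\tfrac{24}{625}(1-\delta).\eeq
They carry the constant symplectic form:
\beq\label{sympl}\begin{split}\{f,\tilde f\}={}&fD(\delta D^2\tilde f)-\tilde fD(\delta D^2f)-\delta(Df\,D^2\tilde f-D\tilde f\,D^2f)\\&-\tfrac25(1-\delta)(fD\tilde f-\tilde fDf).\end{split}\eeq
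A \emph{frame} is a pair of independent periods with $\{X_0,X_1\}=0$. Its flat coordinate is $t=X_1/X_0$, and its Yamaguchi--Yau generators \cite{YY} are:
\beq Y_k=\frac{D^kX_0}{X_0}\quad(k=1,2,3),\qquad Y_4=\frac{D^2t}{Dt}.\eeq
Equation \eqref{PF} eliminates $D^4X_0$, and $\{X_0,tX_0\}=0$ eliminates $D^3t$. Hence all the ratios $D^kX_0/X_0$ and $D^kt/Dt$ with $k\geq1$ are given by elements of $\mathsf R=\C[\delta^{\pm1}][Y_1,\dots,Y_4]$ that do not depend on the frame. We call $\mathsf S\subset\mathsf R$ the $\C[q]$-algebra generated by these elements.

The \emph{large radius frame} $(I_0,I_1)$ has flat coordinate $\tau=I_1/I_0$ and is defined by:
\beq\label{Ik} \sum_{k=0}^3I_k\theta^k=\sum_{d\geq0}q^{d+\theta}\,\frac{\prod_{m=1}^{5d}(5\theta+m)}{\prod_{m=1}^d(\theta+m)^5}\mod\theta^4.\eeq
We need the following standard fact.

\begin{lemma}\label{indep} In the large radius frame, $Y_1,\dots,Y_4$ are algebraically independent over $\C(q)$, and therefore over its algebraic extensions.\end{lemma}

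Indeed, a polynomial relation persists under monodromy. The monodromy group is Zariski dense in ${\rm Sp}_4(\C)$ \cite{BH}, which acts transitively on frames, so the relation holds in every frame. At a regular point $q$, the $3$-jet of $X_0$ and the $2$-jet of $t$ can be prescribed freely, provided $X_0\,Dt\neq0$. The relation is therefore trivial.

\subsection{The gap}

By the main theorem of \cite{CGL}, for each $g\geq2$ there is $P_g\in\mathsf R$ whose value in the large radius frame is $I_0^{2-2g}F_g(\tau)$. It is unique by lemma \ref{indep}.

At $\delta=0$ the exponents of \eqref{PF} are $0,1,1,2$. The power series solutions converge and are parametrized by their $2$-jets. Evaluating \eqref{sympl} at $\delta=0$ shows that the \emph{vanishing period}
\beq\label{vanishing} X_1=\sqrt5\,\big(\delta+\tfrac7{10}\delta^2+O(\delta^3)\big)\eeq
is orthogonal to all of them. A \emph{conifold frame} consists of this $X_1$ and of any period $X_0$ that is holomorphic and non-zero at $\delta=0$. In such a frame $X_0$ and $Dt$ are units of $\Oo=\C[[\delta]]$, so \textbf{the elements of $\mathsf S$ take values in $\Oo$}. As in \cite{HKQ}, the conifold potential is $F_g^c=X_0^{2g-2}P_g$, evaluated in a conifold frame. It is meromorphic at $t=0$.

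\begin{theorem}\label{main} For every $g\geq2$ and every conifold frame:
\beq\boxed{\,F_g^c(t)-\frac{(-1)^{g-1}B_{2g}}{2g(2g-2)}\,t^{2-2g}\ \text{ is holomorphic at }t=0.\,}\eeq
\end{theorem}

\section{Gromov--Witten side}

\subsection{Notations and graph sums}

We use Givental's formalism \cite{Giv} in the following form. Let $E$ be a finite-dimensional space with a non-degenerate symmetric form $(\,,)$, and let $\eta_E\in E\otimes E$ be the inverse form. Scalars are extended when needed. On $E[[z]]$ we put $\langle f,\tilde f\rangle=(f(z),\tilde f(-z))$.

A \emph{system of vertices} $C$ is a family of symmetric $n$-linear forms $C_{h,n}$ on $E[[z]]$, for $2h-2+n>0$, which vanish when the total degree in $z$ exceeds $3h-3+n$. Let $V\in(E\otimes E)[[z,z']]$ be symmetric. We define $(V*C)_{h,n}$ as the sum over connected stable graphs of genus $h$ with $n$ labelled legs, with $C$ at the vertices, $V$ on the edges, and the weight $1/|{\rm Aut}|$. This is again a system of vertices. Colouring the edges with two colours gives:
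\beq\label{compose} (V+V')*C=V'*(V*C).\eeq

A basis $b=(b_i)$ of $E[[z]]$ is \emph{good} if its Gram matrix $G=(\langle b_i,b_j\rangle)$ does not depend on $z$. It then defines the edge:
\beq V_b=\frac{\eta_E-\sum_{i,j}(G^{-1})_{ij}\,b_i(z)\otimes b_j(z')}{z+z'}.\eeq

\begin{lemma}\label{change} Let $b$ and $b'=M(z)b$ be good bases. Assume that the coefficients of $M$, $G^{-1}$ and $G'^{-1}$ lie in a ring $A$. Then $V_{b'}-V_b=\sum Z_{ij}\,b_i(z)\otimes b_j(z')$ with $Z_{ij}\in A[[z,z']]$.\end{lemma}

Indeed, $(z+z')Z=G^{-1}-M(z)^TG'^{-1}M(z')$. The right-hand side vanishes at $z'=-z$ because $G'=M(z)GM(-z)^T$.

Finally, take $E=\C^N$ with its standard form, and $J=(J_\alpha)\in E[[z]]$ with all $J_\alpha(0)\neq0$. The \emph{point vertices} $C^J$ vanish unless all arguments lie on the same coordinate axis $\alpha$, and there:
\beq\label{CJ} C^J_{h,n}(z^{k_1},\dots,z^{k_n})=\sum_{m\geq0}\frac{J_\alpha(0)^{2-2h-n-m}}{m!}\int_{\overline{\mathcal M}_{h,n+m}}\prod_{i\leq n}\psi_i^{k_i}\prod_{i>n}\psi_i\big(J_\alpha(0)-J_\alpha(\psi_i)\big).\eeq
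These are the derivatives of the Witten--Kontsevich potentials at the times $\sum t_kz^k=z-zJ_\alpha(z)$. The sum is finite and depends only on $J$ modulo $z^{3h-2+n}$.

\subsection{The theorem of Chang, Guo and Li}

We fix $g\geq2$ and a sufficiently large odd prime $N$, in particular $N>3g$. In this section only the types $(h,n)$ with $3h-3+n\leq3g-3$ occur. Put $\zeta=e^{2\pi i/N}$ and:
\beq E=\C[p]/\big(p^4(p^N-1)\big),\qquad (f,\tilde f)=\sum_{\text{finite poles}}\Res\frac{5f\tilde f\,dp}{p^4(1-p^N)}.\eeq
We have an orthogonal decomposition $E=E_Q\oplus E_\pt$. The summand $E_Q$ is the even cohomology of $Q$ with its Poincar\'e pairing, and $p$ restricts there to the hyperplane class $H$. The summand $E_\pt$ is spanned by the idempotents of the points $p=\zeta^\alpha$, whose squared norms are $-5/(N\zeta^{3\alpha})$. Normalizing them identifies $E_\pt$ with $\C^N$. Define:
\beq \mathbb I=\sum_{d\geq0}q^d\frac{\prod_{m=1}^{5d}(5p-mz)}{\prod_{m=1}^d(p-mz)^5\big(1-(p-mz)^N\big)},\qquad \Gamma^*(u)=\exp\sum_{k\geq1}\frac{B_{2k}\,u^{1-2k}}{2k(2k-1)},\eeq
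\beq \Gamma_\alpha(z)=\frac{\Gamma^*(\zeta^\alpha/z)^5}{\Gamma^*(5\zeta^\alpha/z)}\prod_{\beta\neq\alpha}\Gamma^*\Big(\frac{\zeta^\alpha-\zeta^\beta}{z}\Big).\eeq
The coefficients of $\mathbb I$ are expanded at $z=0$. Let $S_\tau(z)$ be Givental's genus $0$ fundamental solution for $Q$ at $\tau H$. It preserves $E_+={\rm span}(H^2,H^3)$ and acts as $1+\tau H/z$ on $E_Q/E_+$.

\begin{proposition}[\cite{CGL}, see also \cite{CGLL,CGL2}]\label{NMSP}
There are an isometry $\rho\in{\rm End}(E)[[q,z]]$ of $\langle\,,\rangle$ and elements $\chi_0=1,\chi_1,\dots,\chi_{N+3}$ of $E[q,z]$, with $\chi_j=p^j+(\text{lower powers of }p)$, having the following properties.

(i) We have:
\beq\label{rho} \rho\chi_j|_Q=S_\tau\,(-zD)^j\big(q^{-H/z}\,\mathbb I|_Q\big),\qquad \rho\chi_j|_{p=\zeta^\alpha}=\Gamma_\alpha\,e^{\tau_\alpha/z}(\zeta^\alpha-zD)^j\,\mathbb I|_{p=\zeta^\alpha},\eeq
where $\tau_\alpha\in q\C[[q]]$ is the unique series that removes the negative powers of $z$.

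(ii) Let $\pi$ be the $E_\pt$ component of $\rho$, and let $J=\pi\chi_0$. Let $C$ be the direct sum of $C^J$ and of the following vertices on $E_Q$, where the classes $\bar\psi_i$ are pulled back from $\overline{\mathcal M}_{h,n}$:
\beq\label{CQ} C^Q_{h,n}(H^{a_1}z^{k_1},\dots,H^{a_n}z^{k_n})=I_0^{2-2h-n}\sum_de^{d\tau}\int_{[\overline{\mathcal M}_{h,n}(Q,d)]^{\rm vir}}\prod_i{\rm ev}_i^*H^{a_i}\,\bar\psi_i^{k_i}.\eeq
Let $V_\rho$ be the edge of the good basis $(\rho p^j)_{0\leq j\leq N+3}$. Then:
\beq\label{poly} (V_\rho*C)_{h,n}\big(z^{k_1}\rho p^{j_1},\dots,z^{k_n}\rho p^{j_n}\big)\in\C[q].\eeq
\end{proposition}

The quantities \eqref{poly} are the $[0,1]$-correlators of \cite{CGL}. The proposition combines their graph formula, their polynomiality and the genus $0$ mirror formula, with the following conventions. The equivariant parameter is $1$ and the Novikov variable is $-q$. The pairing is multiplied by $-1$ and the genus $h$ correlators by $(-1)^{h-1}$. The operator $\rho$ is the inverse $R$-matrix, and $\chi_j=(p\star\,-\,zD)^j1$ with $\star$ the quantum product. The factor $\Gamma_\alpha$ comes from Mumford's formula \cite{Mum} for the Hodge classes at the point $\alpha$. The power of $I_0$ in \eqref{CQ} sums the dilaton leaves, since $\rho1|_Q=I_0+O(z^{N-3})$.

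\subsection{Saddle points}

Let $x$ be a function with non-degenerate critical points $p_\alpha$. Near each of them, choose a coordinate $s$ with $x=x(p_\alpha)+s^2/2$. We denote by $\I=(\I_\alpha)$ the formal Gaussian integrals of one-forms:
\beq\label{defI} \I_\alpha\Big[\sum_kc_ks^kds\Big]=\sum_k(2k-1)!!\,c_{2k}z^k,\qquad\text{so that}\qquad \I[z\,d\varphi-\varphi\,dx]=0.\eeq
We apply this to:
\beq\label{xp} x(p)=\int_0^p\log\frac{1-\delta}{1-p'^N}\,dp',\qquad p_\alpha=\zeta^\alpha L,\qquad L=\delta^{1/N},\eeq
with the amplitude:
\beq a(p)=\frac{\sqrt{-5}}{p^2}\,\frac{\Gamma^*(p/z)^5}{\Gamma^*(5p/z)}\,a_+(p),\qquad a_+(p)=(1-p^N)^{-1/2}\prod_{\beta=1}^N\Gamma^*\Big(\frac{p-\zeta^\beta}{z}\Big).\eeq

\begin{lemma}\label{saddle} For suitable signs of the coordinates $s$, we have $\pi\chi_j=\I[p^ja\,dp]$.\end{lemma}

The proof is in appendix \ref{AppA}. Since $(1-p^N)x''=Np^{N-1}$ and $N$ is odd, the lemma shows that the coefficients of $\pi$ lie in $\C(L)$. They can therefore be expanded at the conifold point.

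\subsection{Decoupling the quintic from the points}

Let $s_n$ be the polynomial such that $s_n(d)=1^n+\dots+d^n$, and put:
\beq \Ho(\theta)=\exp\sum_{k\geq1}\frac{(-z)^{Nk}}{k}s_{Nk}(\theta)=1+O(z^N),\qquad\frac{\Ho(\theta)}{\Ho(\theta-1)}=\frac1{1-(-z\theta)^N}.\eeq
To a frame we attach linear forms on $E[[z]]$, defined on the basis $(\chi_j)$ by:
\beq\label{uv} u_i(\chi_j)=(-zD)^j\Ho(D)X_i,\qquad v_0=\frac{u_0}{X_0},\qquad v_1=\frac{tu_0-u_1}{zX_0\,Dt}.\eeq
By the Leibniz rule, $v_0(\chi_j)$ and $v_1(\chi_j)$ are given by elements of $\mathsf S[[z]]$ that do not depend on the frame, and:
\beq\label{vmodz} v_i(\chi_j)=\delta_{ij}+O(z).\eeq

\begin{proposition}\label{decouple} There are $e_1,\dots,e_N\in E\otimes\mathsf S[[z]]$, annihilated by $v_0$ and $v_1$, such that $\pi e=(\pi e_j)$ is a good basis of $E_\pt[[z]]$ with Gram matrix in $GL_N(\C[q])$. Moreover, in the ring $\C(L)[Y_1,\dots,Y_4]$:
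\beq\label{dec}\boxed{\,P_g+(V_{\pi e}*C^J)_{g,0}\in\mathsf S.\,}\eeq
\end{proposition}

The proof is in appendix \ref{AppB}. Since \eqref{dec} is a polynomial identity, we may evaluate it in a conifold frame. Thus \textbf{the polar part of $P_g$ is determined by the points alone}.

\subsection{Getting the spectral curve}

When $\delta\to0$, the critical points $p_\alpha$ collide at the pole of $a$. Put $r=N+1$.

\begin{proposition}\label{curve} There are a series $\epsilon=\delta+O(\delta^2)$ and a formal coordinate $w\in p\,\Oo[[p]]$ such that $x=w^r/r-\epsilon w$. Let $\Lambda$ be the $\Oo[[z]]$-module spanned by the $\I[w^jdw]$ with $0\leq j<N$. In a conifold frame we have $\pi e_j\in\Lambda$ for all $j$. Moreover:
\beq\label{Jdec} J=\kappa\,\I\big[d(1/w)\big]+J'+O(z^{N-1}),\qquad J'\in\Lambda,\eeq
where $\kappa$ is a unit of $\Oo$ satisfying $(\kappa\epsilon)^2=-X_1^2$.
\end{proposition}

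The proof is in appendix \ref{AppC}. We are thus led to the spectral curve:
\beq\label{SC}\boxed{\,x(w)=\frac{w^r}{r}-\epsilon w,\qquad y(w)=\frac1w.\,}\eeq

\section{Topological recursion and invariants}

\subsection{Loop equations and graph formula}

Until section \ref{concl}, $\epsilon$ is a non-zero complex number. All identities are algebraic in $\epsilon^{1/N}$, so they also hold for the series $\epsilon$ of proposition \ref{curve}.

The branchpoints $w_\alpha$ of \eqref{SC} are the roots of $w^N=\epsilon$. They are simple, and the values $x(w_\alpha)=-N\epsilon w_\alpha/r$ are distinct and non-zero. Let $\bar w$ be the local conjugate of $w$. The recursion of \cite{EO} starts from $\omega_{0,1}=y\,dx$ and $\omega_{0,2}=\frac{dw\,dw'}{(w-w')^2}$. For $2h-2+n>0$ it produces rational forms $\omega_{h,n}$ with poles only at the branchpoints. The series $\Omega_n=\sum_h\hbar^{2h-2+n}\omega_{h,n}$ obey the loop equations \cite{BEO}, which say that
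\beq\label{loop}\frac{\Omega_n(w,I)+\Omega_n(\bar w,I)}{dx},\qquad\frac{\Omega_{n+1}(w,\bar w,I)+\sum_{I_1\sqcup I_2=I}\Omega_{|I_1|+1}(w,I_1)\,\Omega_{|I_2|+1}(\bar w,I_2)}{dx^2}\eeq
are holomorphic at each $w_\alpha$. Here $I$ is a set of $n-1$ further variables. The free energies are $F^{(g)}=\frac1{2-2g}\sum_\alpha\Res_{w_\alpha}\Phi\,\omega_{g,1}$, where $d\Phi=y\,dx$.

Put $J^0=\I[dy]$ and $V^0_{\alpha\beta}=(\I_\alpha\otimes\I_\beta)\big[\omega_{0,2}-\delta_{\alpha\beta}\frac{ds\,ds'}{(s-s')^2}\big]$. The graph formula of \cite{Eyn,DOSS} states that, for $n\geq1$ and functions $\varphi_i$ holomorphic near the branchpoints:
\beq\label{dict}(V^0*C^{J^0})_{h,n}\big(\I[d\varphi_1],\dots,\I[d\varphi_n]\big)=(-1)^n\sum_{\alpha_1,\dots,\alpha_n}\Res_{w_{\alpha_1}}\cdots\Res_{w_{\alpha_n}}\varphi_1\cdots\varphi_n\,\omega_{h,n}.\eeq
Since $\I[d\Phi]=zJ^0$, the dilaton equation then gives $(V^0*C^{J^0})_{g,0}=F^{(g)}$.

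\begin{lemma}\label{V0} The $\I[w^jdw]$ with $0\leq j<N$ form a good basis with Gram matrix $(\delta_{i+j,N-1})$. Its edge is $V^0$.\end{lemma}

To see this, write the form defining $V^0_{\alpha\beta}$ as $d_wd_{w'}\ell$, with $\ell=\log(w-w')-\delta_{\alpha\beta}\log(s-s')$. By \eqref{defI}, multiplying by $z+z'$ replaces this form with:
\beq dx(w)\,d_{w'}\ell+dx(w')\,d_w\ell=\delta_{\alpha\beta}\,ds\,ds'-\sum_{i+j=N-1}w^iw'^j\,dw\,dw'.\eeq
As $\I_\alpha[ds]=1$, this is the formula for the edge. Setting $z'=-z$ gives the Gram matrix.

\medskip

The next section proves the following:

\begin{theorem}\label{model} (a) For $n\geq1$ and $2h-2+n>0$, the coefficients of the expansion of $\omega_{h,n}$ at infinity are polynomials in $\epsilon$.

(b) For $g\geq2$ we have $F^{(g)}=-\frac{B_{2g}}{2g(2g-2)}\,\epsilon^{2-2g}$.
\end{theorem}

The curve \eqref{SC} also governs the deformed Theta classes of \cite{CGG}, which give a geometric explanation of (a). For $N=1$ it is the Bessel curve, whose free energies are computed in \cite{IKT}. The Lax pair below gives both statements for every $N$.

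\subsection{Computation of the first order}

As a check, take $N=1$ and $\epsilon=1$. Then $V^0=0$ and $-J^0=1+3z+15z^2+105z^3+\dots$. The overall sign of $J^0$ does not affect $F^{(2)}$, so we may use the times $(t_2,t_3,t_4)=(-3,-15,-105)$. The genus $2$ intersection numbers give:
\beq F^{(2)}=\frac{t_4}{1152}+\frac{29\,t_2t_3}{5760}+\frac{7\,t_2^3}{1440}=\frac1{240}=-\frac{B_4}{8}.\eeq

\section{Determinantal formulas on the integrable system side}

\subsection{The Lax system}

Let $U(\eta)=-\frac{\eta^{-N}}{rN}-\epsilon\log\eta$, so that the curve \eqref{SC} reads $x=U'(y)$. We define wave functions by formal expansion at the saddle point $\eta=y(w)$:
\beq\psi_k(w)=\frac1{\sqrt{2\pi\hbar}}\int\eta^{-k}e^{(x\eta-U(\eta))/\hbar}d\eta=\frac{w^k\,e^{\Phi/\hbar}}{\sqrt{U''(y)}}\big(1+O(\hbar)\big).\eeq
Here $\Phi=xy-U(y)=w^N/N-\epsilon\log w-\epsilon$. Let $\phi_k$ be the same series with $\hbar$ replaced by $-\hbar$. We have $\hbar\partial_x\psi_k=\psi_{k-1}$, and integration by parts gives $x\psi_0=\psi_r/r-\epsilon\psi_1$. Let $w^{(1)},\dots,w^{(r)}$ be the preimages of $x$. The matrix $\Psi=(\psi_k(w^{(a)}))_{1\leq k,a\leq r}$ satisfies:
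\beq\label{Lax}\hbar\,\partial_x\Psi(x,\epsilon)=\mathcal D\,\Psi(x,\epsilon),\qquad\Psi(x,\epsilon+\hbar)=\mathcal D\,\Psi(x,\epsilon).\eeq
The first row of $\mathcal D$ is $(-\frac\epsilon x,0,\dots,0,\frac1{rx})$. Its other non-zero entries are ones just below the diagonal.

Let $\mathbb E[f(\eta,\tilde\eta)]$ denote the double saddle point expansion for which $\mathbb E[\eta^{-k}\tilde\eta^{-l}]=\psi_k(w)\phi_l(\tilde w)$. For $w\neq\tilde w$ we define the kernel:
\beq K(w,\tilde w)=\mathbb E\Big[\frac1{\eta-\tilde\eta}\Big].\eeq
Kernels of this form are familiar from $x$--$y$ duality \cite{ABDKS}. Integrating $\partial_\eta+\partial_{\tilde\eta}$ by parts gives a Christoffel--Darboux formula:
\beq\label{CD}\mathcal K:=(x-\tilde x)K=\mathbb E\Big[\frac{U'(\eta)-U'(\tilde\eta)}{\eta-\tilde\eta}\Big]=\epsilon\,\psi_1(w)\phi_1(\tilde w)-\frac1r\sum_{k=1}^r\psi_k(w)\phi_{r+1-k}(\tilde w).\eeq
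Thus $\mathcal K=0$ when $x=\tilde x$ and $w\neq\tilde w$. We also have $\hbar(\partial_x+\partial_{\tilde x})\mathcal K=(x-\tilde x)\psi_0\phi_0$, so $\mathcal K(w,w)$ is constant. Its leading term is $1$, and its corrections vanish at $w=\infty$ by \eqref{WKB} below. Hence $\mathcal K(w,w)=1$. It follows that $\Psi$ is invertible and:
\beq K(w^{(a)},\tilde w^{(b)})=\frac{\big(\Psi(\tilde x)^{-1}\Psi(x)\big)_{ba}}{x-\tilde x}.\eeq

The determinantal correlation functions of \cite{BE,BBE} are:
\beq\label{det}W_1=\partial_x\mathcal K\big|_{\tilde w=w}\,dx,\qquad W_n=(-1)^{n-1}\sum_{n\text{-cycles }c}\ \prod_{i=1}^nK(w_i,w_{c(i)})\,dx(w_i).\eeq
It is proved there that the two sums
\beq\label{global}\begin{gathered}\frac1{dx}\sum_aW_n(w^{(a)},I),\\ \frac1{dx^2}\sum_{a<b}\Big(W_{n+1}(w^{(a)},w^{(b)},I)+\sum_{I_1\sqcup I_2=I}W_{|I_1|+1}(w^{(a)},I_1)\,W_{|I_2|+1}(w^{(b)},I_2)\Big)\end{gathered}\eeq
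are rational in $x$, with finite poles only at the poles of $\mathcal D$ and at the points of $x(I)$. These are algebraic consequences of the differential system, so they apply to our formal solution.

\subsection{Uniqueness of the solution of the loop equations}

Following \cite{MEB}, we isolate conditions that select one solution of the loop equations. No condition on filling fractions is needed in genus $0$.

\medskip
\underline{Hypothesis 1}: The $W_n$ are series in $\hbar$ whose coefficients are rational forms. Moreover $W_1=y\,dx/\hbar+O(\hbar)$, and $W_n=O(1)$ for $n\geq2$.

\medskip
\underline{Hypothesis 2}: In each variable, the forms $W_1-y\,dx/\hbar$, $W_2-\omega_{0,2}$ and $W_n$ for $n\geq3$ have poles only at the branchpoints. The one exception allowed is a simple pole of the first form at $w=0$.

\begin{proposition}\label{unique} Under these hypotheses, $W_n=\Omega_n$ for all $n\geq1$.\end{proposition}

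We first localize \eqref{global} near $x(w_\alpha)$, where $\mathcal D$ is regular. By hypothesis 2, the sheets other than $w,\bar w$ contribute regular terms to the first sum. This gives the first equation of \eqref{loop} for $W_n$. In the second sum, the terms involving neither $w$ nor $\bar w$ are regular. Those involving exactly one of them add up to a regular function, by the equation just obtained. This leaves the second equation of \eqref{loop}.

We now use induction on the order in $\hbar$, as in \cite{BEM}. Suppose that $m\geq0$ is the lowest order at which some $W_n-\Omega_n$ is non-zero, and let $\varpi(w,I)$ be that coefficient. Take the differences of the two loop equations, at orders $\hbar^m$ and $\hbar^{m-1}$ respectively. We find that
\beq\frac{\varpi(w,I)+\varpi(\bar w,I)}{dx}\qquad\text{and}\qquad\frac{y(\bar w)\varpi(w,I)+y(w)\varpi(\bar w,I)}{dx}\eeq
are holomorphic at $w_\alpha$. So is $(y(\bar w)-y(w))\varpi(w,I)/dx$. Both $y(\bar w)-y(w)$ and $dx$ have a simple zero, so $\varpi$ is holomorphic at $w_\alpha$. By hypothesis 2, $\varpi$ is then a form on the sphere whose only possible singularity is one simple pole. Hence $\varpi=0$, a contradiction.

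\subsection{Validation of hypotheses $1$ and $2$}

Put $\Delta=w^N-\epsilon$ and substitute $\eta=y(1+\xi)$ in the integrals. The Taylor coefficients of the phase in $\xi$, from the second one on, are linear combinations of $\epsilon$ and $\Delta$. The quadratic term is $\Delta\xi^2/2$. Wick's formula therefore gives:
\beq\label{WKB}\psi_k=\frac{w^k\,e^{\Phi/\hbar}}{\sqrt{U''(y)}}\Big(1+\sum_{m\geq1}\frac{\hbar^m}{\Delta^m}\,c_{k,m}(\epsilon/\Delta)\Big),\eeq
with polynomials $c_{k,m}$. Repeated application of $y\partial_y$ and $\tilde y\partial_{\tilde y}$ multiplies $\frac1{y-\tilde y}$ by polynomials in $\frac w{w-\tilde w}$. Since $dx=U''(y)\,dy$, we get:
\beq\label{Kexp}K\sqrt{dx\,d\tilde x}=e^{(\Phi-\tilde\Phi)/\hbar}\,\frac{\sqrt{dy\,d\tilde y}}{y-\tilde y}\Big(1+\sum_{m\geq1}\hbar^mK_m\Big),\quad K_m\in\C\Big[\epsilon,\frac1\Delta,\frac1{\tilde\Delta},\frac w{w-\tilde w}\Big].\eeq

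Let $n\geq2$. The exponentials cancel along each cycle of \eqref{det}, which gives hypothesis 1. By \eqref{Kexp}, each term is regular at $w_i=0$ and $w_i=\infty$, and its poles lie at the branchpoints and on the diagonals. In particular, \textbf{there is no pole when two distinct points have the same image under $x$}.

For $n\geq3$, a pole on a diagonal is at most simple, so it is absent because $W_n$ is symmetric. For $n=2$, the product $\mathcal K(w,\tilde w)\mathcal K(\tilde w,w)$ is symmetric and equals $1$ on the diagonal, so $W_2-\omega_{0,2}$ is regular there.

Let $n=1$. Changing the sign of $\hbar$ turns $K(w,\tilde w)$ into $-K(\tilde w,w)$, so $W_1$ is odd in $\hbar$. Inserting \eqref{WKB} into the $x$-derivative of \eqref{CD} gives:
\beq\label{W1}W_1=\frac{y\,dx}\hbar+\sum_{h\geq1}\frac{\hbar^{2h-1}}{\Delta^{2h-1}}\,c_h(\epsilon/\Delta)\,\frac{dw}w,\eeq
with polynomials $c_h$.

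Both hypotheses hold, and so $W_n=\Omega_n$. Now expand \eqref{Kexp} and \eqref{W1} in the region $|w_1|\gg\dots\gg|w_n|\gg1$. Only non-negative powers of $\epsilon$ appear. This proves theorem \ref{model}(a).

\subsection{The second equation of the Lax pair}

At fixed $x$ and $\tilde x$, the shift $\epsilon\to\epsilon\pm\hbar$ multiplies the integrand of $K$ by $(\eta/\tilde\eta)^{\pm1}$. Hence:
\beq K(\epsilon+\hbar)-2K(\epsilon)+K(\epsilon-\hbar)=\mathbb E\Big[\frac{\eta-\tilde\eta}{\eta\tilde\eta}\Big]=\hbar(\partial_x+\partial_{\tilde x})\,\psi_1(w)\phi_1(\tilde w).\eeq
On the diagonal this becomes:
\beq\label{Toda}4\sinh^2(\hbar\partial_\epsilon/2)\,W_1=\hbar\,d(\psi_1\phi_1).\eeq

We integrate \eqref{Toda} from $w=0$ to $w=\infty$, along a ray that avoids the branchpoints. By \eqref{WKB}, $\psi_1\phi_1$ vanishes at infinity, and $\psi_k\phi_{r+1-k}=O(w^N)$ at $w=0$. The identity $\mathcal K(w,w)=1$ then gives $\psi_1\phi_1=1/\epsilon$ at $w=0$.

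The derivative in $\epsilon$ at fixed $x$ is $\partial_\epsilon+\frac w\Delta\partial_w$. The vector field $\frac w\Delta\partial_w$ vanishes at both endpoints, so this derivative commutes with the integration of $\omega_{h,1}$ for $h\geq1$. For the leading term we have $\partial_\epsilon^2\Phi=-1/\Delta$ at fixed $x$. Thus $\int_0^\infty\partial_\epsilon^k(y\,dx)=-\partial_\epsilon^k(\epsilon\log\epsilon)$ for $k\geq2$. Altogether:
\beq4\sinh^2(\hbar\partial_\epsilon/2)\,T=\frac{\hbar^2}\epsilon,\qquad\text{where}\quad T=\epsilon\log\epsilon-\sum_{h\geq1}\hbar^{2h}\int_0^\infty\omega_{h,1}.\eeq
Using $\frac{u^2}{4\sinh^2(u/2)}=\sum_h(1-2h)B_{2h}\frac{u^{2h}}{(2h)!}$, we get $\partial_\epsilon^2T=\sum_h(1-2h)B_{2h}\hbar^{2h}\epsilon^{-2h-1}$. By \eqref{W1}, $\int_0^\infty\omega_{h,1}$ is proportional to $\epsilon^{1-2h}$. Therefore:
\beq\int_0^\infty\omega_{h,1}=\frac{B_{2h}}{2h}\,\epsilon^{1-2h}.\eeq

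Let $g\geq2$. By \eqref{W1}, the polynomial part of $\Phi$ times $\omega_{g,1}$ has no residue at infinity, so it does not contribute to $F^{(g)}$. For the term $-\epsilon\log w$, a keyhole contour gives $\sum_\alpha\Res\Phi\,\omega_{g,1}=\epsilon\int_0^\infty\omega_{g,1}$. This proves theorem \ref{model}(b).

\subsection{Conclusion and outlook}\label{concl}

We can now prove theorem \ref{main}. Fix a conifold frame and work over $\C((L))$. By proposition \ref{decouple}:
\beq\label{step1}P_g\equiv-(V_{\pi e}*C^J)_{g,0}\mod\Oo.\eeq
The right-hand side involves $J$ only modulo $z^{3g-2}$. As $N>3g$, equation \eqref{Jdec} allows us to take $J=\kappa J^0+J'$ with $J'\in\Lambda$. By proposition \ref{curve} and lemmas \ref{change} and \ref{V0}, we have $V_{\pi e}=V^0+Z$, with $Z$ in the completed tensor square of $\Lambda$ over $\Oo$.

Put $\widehat C=V^0*C^{\kappa J^0}$. By \eqref{CJ} we have $\widehat C_{h,n}=\kappa^{2-2h-n}(V^0*C^{J^0})_{h,n}$. By \eqref{defI}, each $z^k\I[w^jdw]$ equals $\I[d\varphi]$ for some polynomial $\varphi\in\C[\epsilon,w]$. We move the residues of \eqref{dict} to infinity and apply theorem \ref{model}(a). Since $\kappa$ is a unit, we conclude that \textbf{for $n\geq1$, the form $\widehat C_{h,n}$ takes values in $\Oo$ on $\Lambda$}.

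Taylor's formula in the Witten--Kontsevich times, together with \eqref{compose}, gives:
\beq\label{Taylor}(V_{\pi e}*C^J)_{g,0}=\sum_{m\geq0}\frac1{m!}\,(Z*\widehat C)_{g,m}(-zJ',\dots,-zJ').\eeq
The series converges $L$-adically, because \eqref{CJ} is a polynomial in $J_\alpha(0)^{-1}$ and the other coefficients of $J_\alpha$, and $J'_\alpha(0)/J^0_\alpha(0)=O(L^2)$. The right-hand side also contains graphs that are stable only because of the added legs, but these contribute zero. Indeed, such a graph has a genus $0$ vertex with $k$ added legs and at most two other half-edges. The degree in $z$ there is at least $k$, while the dimension is at most $k-1$.

In the graph sums $Z*\widehat C$ of \eqref{Taylor}, all edges and legs lie in $\Lambda$. Every vertex has $n\geq1$, except in the graph with no edge and no leg. By theorem \ref{model}(b) and the relation $(\kappa\epsilon)^2=-X_1^2$:
\beq P_g\equiv-\kappa^{2-2g}F^{(g)}=\frac{B_{2g}}{2g(2g-2)}\,(\kappa\epsilon)^{2-2g}=\frac{(-1)^{g-1}B_{2g}}{2g(2g-2)}\,X_1^{2-2g}\mod\Oo.\eeq
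Multiplying by $X_0^{2g-2}$ proves theorem \ref{main}.

\medskip

In particular, the gap no longer needs to be assumed in the determination of the invariants of the quintic up to genus $53$ described in \cite{LR}.

The geometry of $Q$ entered only through proposition \ref{NMSP} and the virtual dimension. We expect the same proof to apply to the Calabi--Yau hypersurfaces in weighted projective spaces whose mixed-spin-$P$ theory is studied in \cite{Lei}, although we have not carried this out. Threefolds with several K\"ahler parameters would be a natural next case.

\appendix

\section{Saddle point representation: proof of lemma \ref{saddle}}\label{AppA}

This is the usual Mellin--Barnes argument. The Stirling expansion of $(2\pi z)^{-1/2}z^{k/z}\Gamma(k/z)$ is:
\beq\mathcal G(k)=k^{-1/2}e^{(k\log k-k)/z}\,\Gamma^*(k/z),\qquad\text{and}\qquad\mathcal G(k-z)=\frac{\mathcal G(k)}{k-z}.\eeq
Up to a numerical factor and an additive constant in $x$, we have:
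\beq\label{MB}e^{-x/z}a=(-q)^{-p/z}\,\frac{\mathcal G(p)^5}{\mathcal G(5p)}\prod_\beta\mathcal G(p-\zeta^\beta).\eeq
Put $p=\zeta^\alpha+k$ and $\lambda=-5^5q\zeta^\alpha/N$. Up to factors of the same kind, \eqref{MB} equals $\lambda^{-k/z}\mathcal G(k)\mu(k)$. Here $\mu=e^{\mu_{-1}(k)/z}\mu_+(k,z)$ does not depend on $q$, and it satisfies $\mu_{-1}=O(k^2)$, $\mu_+\in\C[[k,z]]$ and $\mu_+(0,z)=\Gamma_\alpha(z)$.

The shift $p\to p-z$ multiplies \eqref{MB} by the ratio of consecutive terms of $\mathbb I$. Hence, for $f(k)=(\zeta^\alpha+k)^j\mu(k)$:
\beq\label{A1}\sum_{d\geq0}\frac{(-\lambda/z)^d}{d!}f(-dz)=\Gamma_\alpha\,(\zeta^\alpha-zD)^j\,\mathbb I|_{p=\zeta^\alpha}.\eeq

On the other hand, apply $f(-z\lambda\partial_\lambda)$ to the Mellin inversion formula for $e^{-\lambda/z}$, with $f$ a polynomial. This gives an identity of saddle point expansions at $k=\lambda$:
\beq\label{A2}\frac{e^{\lambda/z}}{i\sqrt{2\pi z}}\int\lambda^{-k/z}\mathcal G(k)f(k)\,dk=e^{\lambda/z}\sum_{d\geq0}\frac{(-\lambda/z)^d}{d!}f(-dz).\eeq
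It extends to $f=(\zeta^\alpha+k)^j\mu$ as follows. Give $k$, $z$ and $\lambda$ degree $1$. Then $f$ is a sum of homogeneous terms of degree at least $0$, each a polynomial in $k$ and $z^{\pm1}$. After rescaling $k$ and $z$ by $\lambda$, this is the Taylor expansion in the parameter $\lambda$. The rescaled phase is holomorphic in $\lambda$, with a non-degenerate critical point at $\lambda=0$. So the saddle point expansion commutes with the Taylor expansion, and \eqref{A2} holds degree by degree.

Let $-\tau'=-\lambda+O(\lambda^2)$ be the critical value of $k\log(k/\lambda)-k+\mu_{-1}(k)$. Combining \eqref{A1} and \eqref{A2} gives:
\beq\I_\alpha[p^ja\,dp]=c_\alpha\,\Gamma_\alpha\,e^{\tau'/z}(\zeta^\alpha-zD)^j\,\mathbb I|_{p=\zeta^\alpha},\eeq
with a number $c_\alpha$ independent of $j$. The left-hand side has no negative power of $z$, so $\tau'=\tau_\alpha$. For $j=0$ and $z=0$, its square is $-5/(Np_\alpha^{N+3})$. Letting $q\to0$ gives $c_\alpha^2=-5/(N\zeta^{3\alpha})$, which is the squared norm of the idempotent. Comparison with \eqref{rho} proves the lemma.

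\section{An adapted basis: proof of proposition \ref{decouple}}\label{AppB}

We work in the large radius frame. By lemma \ref{indep}, any identity obtained there between elements of $\C(L)[Y_1,\dots,Y_4]$ is an identity of polynomials.

\medskip
\underline{Two isotropic vectors}: With $\theta=-H/z$, the definitions of $\mathbb I$ and $\Ho$ give:
\beq q^{-H/z}\,\mathbb I|_Q=\Ho(\theta)^{-1}\Ho(D)\sum_kI_k\theta^k.\eeq
Modulo $\theta^2$ we have $\Ho(\theta)=1+O(z^N)\,\theta$. Hence \eqref{rho} and \eqref{uv} show that, for every $f\in E[[z]]$:
\beq\label{B1}\rho f|_Q\equiv I_0\,v_0(f)\,1+\Big(I_0\,D\tau\;v_1(f)+O(z^{N-1})\,v_0(f)\Big)H\mod E_+[[z]].\eeq
Define $f_0,f_1\in E\otimes\mathsf S[[z]]$ by $v_i=\langle\,\cdot\,,f_i\rangle$. Since $\rho$ is an isometry, \eqref{B1} implies that $\rho f_0,\rho f_1\in E_+[[z]]$, with:
\beq\label{B2}\rho f_0=\frac{H^3}{5I_0},\qquad\rho f_1=\frac{H^2}{5I_0\,D\tau}+O(z^{N-1}).\eeq
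The space $E_+$ is isotropic, so $\langle f_i,f_j\rangle=0$.

\medskip
\underline{Completion to a good basis over $\mathsf S$}: By \eqref{vmodz}, there are $\mathsf S[[z]]$-combinations $f_0^*,f_1^*$ of $\chi_0,\chi_1$ with $\langle f_i^*,f_j\rangle=\delta_{ij}$. We replace $f_i^*$ by $f_i^*-\frac12\sum_j\langle f_i^*,f_j^*\rangle f_j$, after which $\langle f_i^*,f_j^*\rangle=0$.

Project $\chi_2,\dots,\chi_{N+1}$ onto the orthogonal complement of these four vectors, and let $G(z)$ be the Gram matrix of the projections. By \eqref{vmodz}, $G(0)$ is the matrix of the $(\chi_i,\chi_j)|_{z=0}$ for $2\leq i,j\leq N+1$. Its entries are $0$ for $i+j<N+3$ and $-5$ for $i+j=N+3$. Thus $G(0)\in GL_N(\C[q])$.

Apply the matrix $(G(z)G(0)^{-1})^{-1/2}$, defined by the binomial series, to the projections. We obtain vectors $e_1,\dots,e_N$ with Gram matrix $G(0)$. The family $b=(f_0,f_1,f_0^*,f_1^*,e_1,\dots,e_N)$ has an invertible Gram matrix independent of $z$. It is therefore a good basis of $E\otimes\mathsf S[[z]]$.

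By lemma \ref{change}, the coefficients of $V_{\rho b}-V_\rho$ in the basis $(\rho p^j)$ lie in $\mathsf S[[z,z']]$. Then \eqref{compose} and \eqref{poly} give:
\beq\label{B3}(V_{\rho b}*C)_{g,0}\in\mathsf S.\eeq

\medskip
\underline{Vanishing of the mixed graphs}: By \eqref{B1} we have $\rho e_j\in\pi e_j+E_+[[z]]$. So $\pi e$ also has Gram matrix $G(0)$. Since $\pi f_i=0$, the $E_\pt\otimes E_\pt$ component of $V_{\rho b}$ is $V_{\pi e}$.

Modulo $z^{N-1}$ and $(E_+\oplus E_\pt)[[z]]$, equation \eqref{B1} gives $\rho f_0^*\equiv I_0\,1$ and $\rho f_1^*\equiv I_0\,D\tau\,H$, both in $E_Q$. Consider the terms of the numerator of $V_{\rho b}$ that have $1$ or $H$ in one of the two factors. By \eqref{B2}, those coming from $\rho b$ cancel $\eta_{E_Q}=\frac15\sum_iH^i\otimes H^{3-i}$, up to terms of degree at least $N-1$ in $(z,z')$. The corresponding terms of the edge have degree at least $N-2>3g-3$, so they do not contribute in genus $g$.

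Hence every half-edge at a quintic vertex carries $H^2$ or $H^3$. The virtual dimension of $\overline{\mathcal M}_{h,n}(Q,d)$ is $n$, so such a vertex vanishes when $n\geq1$. The only surviving graph with a quintic vertex is the one without edges:
\beq(V_{\rho b}*C)_{g,0}=I_0^{2-2g}F_g(\tau)+(V_{\pi e}*C^J)_{g,0}.\eeq
Together with \eqref{B3}, this proves the proposition.

\section{Reduction of the poles: proof of proposition \ref{curve}}\label{AppC}

Put $\sigma=-\log(1-\delta)$, so that $D=-\partial_\sigma$ and $\Oo=\C[[\sigma]]$.

\medskip
\underline{The coordinate $w$}: With $P=p^N$, equation \eqref{xp} reads $x/p=-\sigma+P/r+O(P^2)$. We look for $w=p(1+\sum_{n\geq1}\nu_n)$ and $\epsilon=\sigma+\sum_{n\geq1}\epsilon_n\sigma^{n+1}$, where $\nu_n$ is homogeneous of degree $n$ in $(\sigma,P)$. In degree $n+1$, the equation $x/p=(w^r/r-\epsilon w)/p$ prescribes $(P-\sigma)\nu_n-\epsilon_n\sigma^{n+1}$ in terms of earlier coefficients. Division with remainder by $P-\sigma$ solves it.

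\medskip
\underline{Normal form of an amplitude}: Let $\mathcal A=\C[[\sigma,p,z/p]]=\C[[\epsilon,w,z/w]]$. Then $p^ja\,dp\in w^{j-2}\mathcal A\,dw$. Give $p$, $w$ and $L$ weight $1$, give $\sigma$ and $\epsilon$ weight $N$, and give $z$ weight $N+1$. All generators of $\mathcal A$ have positive weight.

Besides $\I$, we use the functional:
\beq\mathcal R[\gamma]=\Res_{w=0}e^{-x/z}\gamma.\eeq
It is first defined on monomials, by expanding the exponential. By homogeneity of $x$, both $\I$ and $\mathcal R$ shift weights by a fixed amount. They therefore extend by continuity to $w^{-2}\mathcal A\,dw$. Both can be computed in either coordinate, and both annihilate $z\,d\varphi-\varphi\,dx$. They thus respect the homogeneous relations:
\beq\label{rel}jz\,w^{j-1}dw\sim(w^N-\epsilon)\,w^jdw,\qquad j\in\mathbb Z.\eeq

A monomial $z^kw^{-n}dw$ of $w^{-2}\mathcal A\,dw$ has $n\leq k+2$. When $k\geq1$ and $n\geq2$, the relation with $j=1-n$ lowers $k$ by one and $n$ by at least one. The relations with $j\geq0$ remove the powers $w^{N+j}$. Hence every $\gamma\in w^{-2}\mathcal A\,dw$ reduces to:
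\beq\label{normal}\gamma\sim\kappa_\gamma\,d\Big(\frac1w\Big)+c_\gamma(z)\frac{dw}w+\gamma_+,\qquad\kappa_\gamma\in\Oo,\quad c_\gamma\in\Oo[[z]],\eeq
where $\gamma_+$ is an $\Oo[[z]]$-combination of the $w^jdw$ with $0\leq j<N$. If $\gamma\in w^{-1}\mathcal A\,dw$, the inequality $n\leq k+1$ is preserved, so $\kappa_\gamma=0$. In all cases:
\beq\label{Rnormal}\mathcal R[\gamma]=-\frac{\kappa_\gamma\epsilon}z+c_\gamma(z).\eeq

\medskip
\underline{The residue is the vanishing period}: Consider the series:
\beq\Theta(\theta)=\frac{\Gamma^*(5\theta)}{\theta^2\,\Gamma^*(\theta)^5}=\theta^{-2}-\tfrac25\theta^{-3}+\dots\eeq
Up to a constant, it is the Stirling expansion of $5^{-5\theta}\Gamma(1+5\theta)/\Gamma(1+\theta)^5$. Hence $(\theta+1)^4\Theta(\theta+1)=\prod_{i=1}^4(\theta+\frac i5)\,\Theta(\theta)$. The coefficient of $\theta^{-1}$ in a Laurent series in $1/\theta$ is invariant under $\theta\to\theta+1$. Since $e^{-\sigma}=5^5q$, it follows that $[\theta^{-1}]\,e^{-\sigma\theta}\Theta(\theta)$ solves \eqref{PF}. This series equals $-\sigma-\sigma^2/5+\dots=-\delta-\frac7{10}\delta^2+\dots$, so by \eqref{vanishing}:
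\beq\label{period}[\theta^{-1}]\,e^{-\sigma\theta}\Theta(\theta)=-X_1/\sqrt5.\eeq

Now put $p=-z\theta$. The Euler--Maclaurin formula for the polynomials $s_n$ gives:
\beq e^{-x(p)/z}a_+(p)=a_+(0)\,e^{-\sigma\theta}\,\Ho(\theta).\eeq
Summing over the roots of unity shows that $a_+(0)=1+O(z^N)$. Using $\Gamma^*(-u)=1/\Gamma^*(u)$ and \eqref{period}, we obtain, with $i=\sqrt{-5}/\sqrt5$:
\beq\label{key}\boxed{\,\mathcal R[p^ja\,dp]=\frac{i\,a_+(0)}z\,(-zD)^j\Ho(D)X_1=\frac{i\,a_+(0)}z\,u_1(\chi_j).\,}\eeq

\medskip
\underline{The vectors $\pi e_j$}: Write $e_j=\sum_kc_k(z)\chi_k$. In a conifold frame, $c_k\in\Oo[[z]]$. By lemma \ref{saddle}, $\pi e_j=\I[\gamma]$ with $\gamma=\sum_kc_kp^ka\,dp$.

Since $v_0(e_j)=0$, equation \eqref{vmodz} shows that $z$ divides $c_0$. Thus $\gamma\in w^{-1}\mathcal A\,dw$ and $\kappa_\gamma=0$. Since also $v_1(e_j)=0$, we have $u_1(e_j)=0$. Then \eqref{Rnormal} and \eqref{key} give $c_\gamma=0$. Therefore $\pi e_j=\I[\gamma_+]\in\Lambda$.

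\medskip
\underline{The vector $J$}: Take $\gamma=a\,dp$ and put $\kappa=\kappa_\gamma$. Equation \eqref{key} gives $\mathcal R[\gamma]=iX_1/z+O(z^{N-1})$. By \eqref{Rnormal}, $\kappa\epsilon=-iX_1$ and $c_\gamma=O(z^{N-1})$. In particular $\kappa$ is a unit of $\Oo$. Applying $\I$ to \eqref{normal} gives \eqref{Jdec}, which completes the proof.

\end{document}
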